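\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Hn}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Bd}{\mathcal{D}}
\newcommand{\Ad}{\mathcal{A}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\Gs}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wstar}{\overset{*}{\rightharpoonup}}
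\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Peridynamics with bond breaking]{On the Local Limit and Optimal Control of a Peridynamics Model with Bond Breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider linearized bond-based peridynamics in dimension $n\ge2$, with bonds that break irreversibly at a critical stretch. We prove that, as the horizon $\de$ and the tolerance in the energy minimization tend to zero, the limit points of its quasistatic evolutions are exactly the crack evolutions of Griffith, Francfort and Marigo. Nothing is assumed about the crack path. Convergence persists for a fully discrete scheme with mesh size $o(\de)$, with no relation between $\de$ and the time step. We deduce the convergence of optimal control problems governed by peridynamic fracture. The main tool is a separation theorem: a set of broken bonds that permits one displacement jump must, up to a negligible set of bonds, disconnect the two sides.
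\end{abstract}

\maketitle

\section{Introduction}

Peridynamics (PD) was proposed by Silling \cite{Si} as a theory in which cracks need no separate description. Material points interact through bonds shorter than a horizon $\de$. A bond is removed for good once its stretch exceeds a threshold \cite{SA}, and cracks are expected to emerge from the accumulation of broken bonds. In the linearized bond-based model, a displacement $u$ and a set $K$ of broken bonds carry the energy
\begin{equation}\label{energy}
\En_\de(u,K)=\iint_{\Bd\setminus K}k_\de(x-y)\,s[u](x,y)^2\,dx\,dy+\frac{\kappa}{\de}\iint_Kk_\de(x-y)\,dx\,dy .
\end{equation}
Here $\Bd$ is the set of bonds attached to the body, $k_\de$ is the interaction kernel, $\kappa>0$, and
\[
s[u](x,y)=\frac{(u(x)-u(y))\cdot(x-y)}{|x-y|^2}.
\]
It pays to break a bond exactly when $|s[u]|$ exceeds the critical stretch $\sqrt{\kappa/\de}$. One customarily calibrates $\kappa$ so that cutting all bonds across a plane costs the fracture toughness $G_c$ per unit area. This presumes that, for small $\de$, broken bonds arrange themselves along surfaces, and that these surfaces grow as Griffith's theory predicts. We prove this for quasistatic loading, where Griffith's theory takes the variational form given to it by Francfort and Marigo \cite{FM}.

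Our point of departure is the work of Mengesha, Salgado and Siktar \cite{MSS} on the optimal control of the unbreakable model, $K=\emptyset$. Building on \cite{MD}, they show that optimal pairs converge to those of linear elasticity, and that their finite element approximation is asymptotically compatible in the sense of \cite{TD}. We carry out this program for the model with bond breaking, in every dimension $n\ge2$. Since \eqref{energy} is not convex and minimizers need not exist, PD evolutions are defined up to a tolerance $\ep\ge0$ in the energy. The results are the following.
\begin{enumerate}[(1)]
\item As $\de,\ep\to0$, PD evolutions converge along a subsequence to a Francfort--Marigo evolution in linearized elasticity. At every time the bond strains converge strongly, and the energy spent on broken bonds converges, as a measure, to $G_c$ times the area measure of the crack. The same holds for an incremental Galerkin scheme with mesh size $h=o(\de)$ and time step tending to zero at any rate (Theorem~\ref{main}).
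\item Every Francfort--Marigo evolution is such a limit of PD evolutions (Theorem~\ref{converse}).
\item Optimal loading programs for PD fracture converge to optimal loading programs for Griffith fracture, if the tolerance does not vanish too fast (Theorem~\ref{control}).
\end{enumerate}

The difficulty is irreversibility. A Griffith crack, once paid for, may open or slide in any way. The set $K$, in contrast, selects bonds by position and direction, and it might permit one jump while resisting another. The same crack would then have to be paid for again. For scalar displacements this is ruled out by the coarea formula, which is unavailable when only projected differences are controlled. We replace it by Theorem~\ref{separation}. Its proof selects a range of displacement amplitudes that is rare at the ends of broken bonds, and shows that within this range approximate rigidity propagates from scale to scale, however many bonds are broken.

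Let us describe the closest earlier work. Models with bond breaking at a fixed horizon are analyzed in \cite{EP,DTT,BLD}; see \cite{PSZ} for a mesh-free discretization. Lipton \cite{Li14,Li16} showed that small horizon limits of cohesive PD dynamics have bounded Griffith energy and solve the wave equation away from the crack. Those results do not identify a law of crack growth. Static $\Ga$-convergence for energies of this type is due to Gobbino \cite{Go} in the scalar case, and to Almi, Davoli, Kubin and Tasso \cite{ADKT} for projected differences. The local limit of quasistatic PD plasticity, a convex problem, is obtained in \cite{KMS}. Irreversible crack growth has been derived from phase-field \cite{Gi}, lattice \cite{FSe}, adaptive finite element \cite{CFS} and eigenfracture \cite{DF} models. In each of these four works either the energy controls the full gradient or the dimension is two. We know of no earlier derivation of a crack growth law of Francfort--Marigo type from PD.

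Several ideas are borrowed. Transferring the jump of a competitor onto the existing crack is the method of Francfort and Larsen \cite{FL}. Friedrich and Solombrino \cite{FS} extended it to planar linearized elasticity through a piecewise Korn inequality, which plays there the role of our separation theorem. The selection of the limit crack follows Dal Maso, Francfort and Toader \cite{DFT}. Fitting a rigid motion on a random simplex comes from \cite{CCF}, and compactness through an auxiliary local field is used for lattices in \cite{CSS}. Our choice of amplitudes is related in spirit to the concentration argument of \cite{FeSt}. Tolerances are used to recover all solutions of a rate-independent problem, and in its control, in \cite{MR,Ri}.

The scope of the results is that of the Francfort--Marigo model. There is no inertia, stability is global, and bonds break in compression as well as in tension, so that the limit has no non-interpenetration condition. The material is homogeneous. We give no rates, and make no claim when $h/\de\not\to0$.

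The paper is organized as follows. Section~\ref{sec:form} formulates the problems, and Section~\ref{sec:prop} collects properties of the energy. Section~\ref{sec:sep} proves the separation theorem. Section~\ref{sec:limit} studies the limit $\de\to0$ at a fixed time. Sections~\ref{sec:ac} and~\ref{sec:oc} treat evolutions and their control.

\section{Problem formulation}\label{sec:form}

\subsection{Notation and assumptions}
Let $n\ge2$, let $\Om\subset\R^n$ be a bounded Lipschitz domain, and fix an open ball $\Om'\supset\overline\Om$. We take $\de<\dist(\Om,\partial\Om')$. We write $\Hn$ for the $(n-1)$-dimensional Hausdorff measure, $\Per$ for the perimeter in $\R^n$, $\hat\xi=\xi/|\xi|$, $U^2=U\times U$, and $H^1=H^1(\R^n;\R^n)$. Open balls are denoted by $B_r(x)$ and $B_r=B_r(0)$, and $\lambda B$ is the concentric dilate of a ball $B$. A \emph{rigid motion} is an affine map with skew-symmetric gradient. A \emph{crack} is a countably $\Hn$-rectifiable Borel subset of $\overline\Om$ of finite $\Hn$ measure. Inclusions between cracks, or between sets of bonds, are understood up to null sets. Constants $c,C>0$ never depend on $\de$ or $h$.

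\begin{assumption}[Kernel]
We have $k_\de=\de^{-n}k(\cdot/\de)$, where $k\ge0$ is radial, vanishes outside $B_1$, has integral one, and has a positive lower bound on $\{\beta\le|\xi|\le1/2\}$ for every $\beta>0$.
\end{assumption}

This includes truncated fractional kernels and the kernel $c|\xi|\one_{B_1}(\xi)$ of \cite{SA}. We set
\[
c_k=\int_{B_1}k(\xi)|\xi_1|\,d\xi,\qquad G_c=\kappa c_k .
\]

A \emph{bond} is a pair $(x,y)\in\R^n\times\R^n$, and $\Bd$ consists of the bonds with at least one end in $\Om$. Sets of broken bonds are symmetric measurable subsets of $\Bd$. For a crack $\Sigma$, let $K[\Sigma]$ be the set of bonds in $\Bd$ whose segment meets $\Sigma$. The set of bonds with exactly one end in $E$ is $\cut(E)$, and $\cut_U(E)=\cut(E)\cap U^2$. Put $Du(x,y)=|x-y|\,s[u](x,y)$ and
\[
m_\de(P)=\frac1\de\iint_Pk_\de(x-y)\,dx\,dy,\qquad
W_\de(u,K;U)=\iint_{U^2\setminus K}k_\de(x-y)\,s[u]^2\,dx\,dy .
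\]
Bonds of length at least $\de$ have measure zero and will be ignored. Strains are compared in the Hilbert space $\Vs=L^2(\R^n\times B_1;k(\xi)\,dx\,d\xi)$, with norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$. With $e(u)$ the symmetric gradient, let
\[
S_\de[u,K](x,\xi)=\big(s[u]\one_{\Bd\setminus K}\big)(x,x+\de\xi),\qquad
S_0[u](x,\xi)=\one_\Om(x)\,e(u)(x)\hat\xi\cdot\hat\xi .
\]
Then $\En_\de(u,K)=W_\de(u,K)+\kappa m_\de(K)$, where $W_\de(u,K):=\|S_\de[u,K]\|^2$. The local energies are
\[
W_0(u):=\|S_0[u]\|^2=\frac1{n(n+2)}\int_\Om\big(2|e(u)|^2+(\tr e(u))^2\big)dx,\qquad
\En_0(u,\Ga)=W_0(u)+G_c\Hn(\Ga).
\]
The \emph{dissipation measure} of $K$ is $\mu_\de[K](A)=\kappa\, m_\de(K\cap(A\times\R^n))$.

We treat the continuous and the discretized model together, the former being the case $h=0$.

\begin{assumption}[Discretization]
Either $h=0$, and there are no cells, or the following hold: $0<h\le\de$; $\Om$ is a polytope; the \emph{cells} are the open simplices, of diameter at most $h$, of a quasi-uniform triangulation of $\Om$; and $k(\xi)|\xi|^{-2}\in L^1(\R^n)$.
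\end{assumption}

For $g\in H^1$, let $X_h(g)$ be the set of measurable fields that equal $g$ outside $\Om$ and are affine on every cell. No continuity across cells is required. The operator $\Pi_h$ replaces a field by its mean on each cell and leaves it unchanged elsewhere. If $h>0$, the integrability assumption gives
\begin{equation}\label{inverse}
\|S_\de[w,K]\|\le C\de^{-1}\|w\|_{L^2(\R^n)} .
\end{equation}
We let $T_x$ be the cell containing $x$, or $T_x=\{x\}$ if there is none. A measurable set $E$ is \emph{resolved} if $T_x\subset E$ for all $x\in E$. When $h=0$ this is no restriction.

The local displacements belong to Dal Maso's space $GSBD^2$, recalled in Section~\ref{sec:prop}. We set
\[
\Ad(g)=\{u:\R^n\to\R^n \mid u|_{\Om'}\in GSBD^2(\Om'),\ u=g\text{ outside }\Om\}.
\]
Throughout the paper $(\de_j,h_j)$ is a sequence with
\begin{equation}\label{regime}
\de_j\to0,\qquad h_j/\de_j\to0,
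\end{equation}
and a subscript $j$ stands for $\de_j$ or $h_j$.

\subsection{Problem set up}
Fix an initial crack $\Ga_0$. It may be empty, and it may contain a part of $\partial\Om$, which is then traction free. The loading is a volumetric boundary datum $g\in\Gs:=W^{1,1}(0,1;H^1)$.

\begin{problem}[Non-local evolution with tolerance $\ep\ge0$]\label{NL}
Find $u(t)\in X_h(g(t))$ and nondecreasing sets of broken bonds $K(t)\supset K[\Ga_0]$, $t\in[0,1]$, such that $S(t)=S_\de[u(t),K(t)]$ is a Borel function of $t$ and, for all $t$,
\begin{align}
\En_\de(u(t),K(t))&\le\En_\de(v,K')+\ep\qquad\text{for all }v\in X_h(g(t)),\ K'\supset K(t),\label{S}\\
\En_\de(u(t),K(t))&\le\En_\de(u(0),K(0))+2\int_0^t\big\langle S(r),S_\de[\Pi_h\dot g(r),\emptyset]\big\rangle\,dr+\ep.\label{E}
\end{align}
At $t=0$ we require \eqref{S} for all $K'\supset K[\Ga_0]$.
\end{problem}

Lemma~\ref{interp} will show that the following scheme produces solutions for every $\ep>0$.

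\begin{problem}[Incremental scheme]\label{scheme}
Given $0=t_0<\dots<t_N=1$ and $\ep_i>0$, put $K^{-1}=K[\Ga_0]$. For $i=0,\dots,N$, choose $u^i\in X_h(g(t_i))$ that minimizes
\[
\iint_{\Bd\setminus K^{i-1}}k_\de(x-y)\min\{s[u]^2,\kappa/\de\}\,dx\,dy
\]
up to an error $\ep_i$, and set $K^i=K^{i-1}\cup\{(x,y)\in\Bd\mid |s[u^i](x,y)|>\sqrt{\kappa/\de}\}$. With $t_i$ the last node not exceeding $t$, define
\begin{equation}\label{interpolant}
u(t)=u^i+\Pi_h(g(t)-g(t_i)),\qquad K(t)=K^i .
\end{equation}
\end{problem}

\begin{problem}[Local evolution]\label{L}
Find $u(t)\in\Ad(g(t))$ and nondecreasing cracks $\Ga(t)\supset\Ga_0\cup J_{u(t)}$, where $J_u$ is the jump set of $u$, such that for all $t\in[0,1]$
\begin{align}
\En_0(u(t),\Ga(t))&\le\En_0(v,\Ga(t)\cup J_v)\qquad\text{for all }v\in\Ad(g(t)),\label{S0}\\
\En_0(u(t),\Ga(t))&=\En_0(u(0),\Ga(0))+2\int_0^t\big\langle S_0[u(r)],S_0[\dot g(r)]\big\rangle\,dr,\label{E0}
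\end{align}
and $\En_0(u(0),\Ga(0))\le\En_0(v,\Ga_0\cup J_v)$ for all $v\in\Ad(g(0))$.
\end{problem}

This is the Francfort--Marigo problem. We do not assume that it has a solution.

Finally, let $Z_{\rm ad}\subset\Gs$ be nonempty and compact, let $\Psi:Z_{\rm ad}\to\R$ be continuous, and let $\pi$ be a finite Borel measure on $[0,1]$. Let $\Phi(t,S,\mu)$ be a real function of $t\in[0,1]$, $S\in\Vs$ and a finite nonnegative measure $\mu$ on $\overline{\Om'}$. We assume that it is bounded on bounded sets, and continuous for strong convergence of $S$ and weak$^*$ convergence of $\mu$. For example, $\Phi=\|S-S_{\rm des}\|^2+\int\psi\,d\mu$ tracks a desired strain and penalizes cracks where the continuous weight $\psi$ is large.

\begin{problem}[Optimal control]\label{OC}
Minimize
\[
I=\Psi(g)+\int_{[0,1]}\Phi(t,S(t),\mu(t))\,d\pi(t)
\]
over $g\in Z_{\rm ad}$ and over the evolutions with datum $g$. In the \emph{non-local} problem these are the solutions of Problem~\ref{NL}, and $\mu(t)=\mu_\de[K(t)]$. In the \emph{local} problem they are the solutions of Problem~\ref{L}, with $S(t)=S_0[u(t)]$ and $\mu(t)=G_c\Hn|_{\Ga(t)}$.
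\end{problem}

\section{Properties of the energy}\label{sec:prop}

\subsection{The local function space}
The vector space $GSBD^2(U)$ was introduced in \cite{DM}. Its elements have an approximate symmetric gradient $e(u)\in L^2$ and a countably rectifiable jump set $J_u$ with $\Hn(J_u)<\infty$. On $J_u$ there are a normal $\nu_u$ and distinct one-sided approximate limits $u^\pm$. For every $\xi\neq0$ and almost every line parallel to $\xi$, the function $u\cdot\hat\xi$ is absolutely continuous on segments that miss $J_u$, with derivative $e(u)\hat\xi\cdot\hat\xi$ \cite[Theorems 8.1 and 9.1]{DM}. Besides these facts and standard measure theory \cite{AFP}, we use two results.

\begin{theorem}[Korn inequality with jumps \cite{CCS}]\label{CCS}
Let $U$ be a bounded Lipschitz domain. For every $v\in GSBD^2(U)$ there are $w\in H^1(U;\R^n)$ and $\om\subset U$ such that $w=v$ in $U\setminus\om$,
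\[
\Per(\om)\le C\Hn(J_v),\qquad \|e(w)\|_{L^2(U)}\le C\|e(v)\|_{L^2(U)} .
\]
The constant depends only on $U$, and is unchanged by translating, rotating or dilating $U$.
\end{theorem}

\begin{theorem}[Compactness {\cite[Theorem 1.1]{CC}}]\label{CC}
Let $v_j\in GSBD^2(\Om')$ with $\|e(v_j)\|_{L^2}+\Hn(J_{v_j})$ bounded. Along a subsequence there are a Caccioppoli partition $(P_l)$ of $\Om'$, rigid motions $a_j^l$, and $v\in GSBD^2(\Om')$ such that $v_j-a_j^l\to v$ a.e.\ in $P_l$, $|a_j^l-a_j^{l'}|\to\infty$ a.e.\ for $l\ne l'$, and $e(v_j)\rightharpoonup e(v)$ in $L^2$.
\end{theorem}

\subsection{Upper bounds}

\begin{lemma}[Elementary estimates]\label{elem}
Let $\sup_jm_j(K_j)<\infty$ and $w\in H^1$.
\begin{enumerate}[\rm(a)]
\item The bonds with an end in $A$ have $m_\de$ measure at most $2|A|/\de$. Moreover, $m_\de(\cut (A))\le\Per(A)$, and $m_\de(K[\Sigma])\le c_k\Hn(\Sigma)$ for every crack $\Sigma$.
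\item If $U$ is convex, then $W_\de(w,\emptyset;U)\le\int_U|e(w)|^2$.
\item If $v\in\Ad(g)$ and $K_j\supset K[J_v]$, then $S_j[v,K_j]\to S_0[v]$ in $\Vs$.
\item We have $\|S_\de[\Pi_hw,K]\|\le C\|w\|_{H^1}$, and $S_j[\Pi_jw,K_j]\to S_0[w]$ in $\Vs$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (a) is immediate, and the second follows from $\|\one_A(\cdot+z)-\one_A\|_{L^1}\le|z|\Per(A)$. By the area formula, the points $x$ for which $[x,x+\de\xi]$ meets $\Sigma$ have volume at most $\de\int_\Sigma|\xi\cdot\nu_\Sigma|\,d\Hn$. This gives the third.

For almost every bond whose segment misses $J_v$,
\begin{equation}\label{slice}
s[v](x,x+\de\xi)=\int_0^1e(v)(x+r\de\xi)\hat\xi\cdot\hat\xi\,dr .
\end{equation}
Jensen's inequality gives (b). By continuity of translations the right side of \eqref{slice} converges in $\Vs$ to $e(v)(x)\hat\xi\cdot\hat\xi$. Also, $K_j$ corresponds to a set of pairs $(x,\xi)$ of measure $\de_jm_j(K_j)\to0$. This proves (c). Part (d) follows from (b), (c), \eqref{inverse} and $\|w-\Pi_hw\|_{L^2}\le h\|\nabla w\|_{L^2}$.
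\end{proof}

\begin{lemma}[Discretization]\label{disc}
Let $v_j=g$ outside $\Om$. Suppose that on each cell, except for cells of total volume $O(h_j)$, $v_j$ coincides with a member of a fixed finite subset of $GSBD^2(\Om')$. Then there are $\bar v_j\in X_j(g)$ and sets of broken bonds $\bar K_j$ such that $m_j(\bar K_j)\to0$ and $\|S_j[v_j-\bar v_j,\bar K_j]\|\to0$.
\end{lemma}

\begin{proof}
Only $h=h_j>0$ needs proof. Let $T$ be a cell on which $v_j$ equals a member $v$ of the finite set, and let $B_T\supset T$ be a ball of radius $h$ centered in $T$. Theorem~\ref{CCS} and the classical Korn--Poincar\'e inequality give a rigid motion $a_T$ and $\om_T\subset B_T$ with
\[
\int_{B_T\setminus\om_T}|v-a_T|^2\le Ch^2\int_{B_T}|e(v)|^2,\qquad|\om_T|\le Ch\Per(\om_T)\le Ch\,\Hn(J_v\cap B_T).
\]
Put $\bar v_j=a_T$ on $T$ and $\bar v_j=0$ on the exceptional cells. Let $\om$ be the union of the exceptional cells and the sets $\om_T\cap T$. The balls $B_T$ have bounded overlap, so $|\om|+\|v_j-\bar v_j\|_{L^2(\R^n\setminus\om)}=O(h)$. Let $\bar K_j$ consist of the bonds with an end in $\om$, and use Lemma~\ref{elem}(a), \eqref{inverse} and \eqref{regime}.
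\end{proof}

\subsection{Rigidity in the presence of broken bonds}
Write $\|a\|_U=\sup_U|a|$. There is $C_0=C_0(n)\ge1$ such that, for every affine map $a\ne0$, bounded open convex set $U$, and ball $B$,
\begin{equation}\label{affine}
\big|U\cap\{|a|\le\lambda\|a\|_U\}\big|\le C_0\lambda|U|\quad(\lambda>0),\qquad\|a\|_{\lambda B}\le\lambda\|a\|_B\quad(\lambda\ge1).
\end{equation}
Both are elementary; for the first, an affine change of variables reduces to $B_1\subset U\subset B_n$.

\begin{lemma}[Fitting a rigid motion]\label{anchor}
For $\alpha>0$ there are $c_\alpha,C_\alpha>0$ with the following property. Let $B$ be a ball, let $A,B'\subset B$ with $|A|\ge\alpha|B|$, and let $P\subset A\times B$ with $|P|\le c_\alpha|B|^2$. For every measurable $u:B\to\R^n$ there are a rigid motion $a$ and $\om\subset B'$ such that
\[
|\om|\le\frac{C_\alpha}{|B|}\,|P\cap(A\times B')|,\qquad\int_{B'\setminus\om}|u-a|^2\le\frac{C_\alpha}{|B|}\iint_{(A\times B)\setminus P}|Du|^2 .
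\]
\end{lemma}

\begin{proof}
By scaling let $B=B_1$, and put $f=|Du|^2\one_{(A\times B)\setminus P}$. Choose $z_0,\dots,z_n$ independently and uniformly in $A$. If $c_\alpha$ is small, then with probability at least $3/4$ their simplex has volume at least $c_\alpha$ and no pair $(z_i,z_l)$, $i\ne l$, lies in $P$. Let $\om$ be the set of $y\in B'$ with $(z_i,y)\in P$ for some $i$. By Markov's inequality we can choose such points so that $|\om|$ obeys the stated bound and
\[
\sum_{i\ne l}f(z_i,z_l)+\sum_i\int_Bf(z_i,y)\,dy\le C_\alpha\iint f .
\]
Let $b$ be the affine map with $b(z_i)=u(z_i)$. The matrix $e(b)$ is determined by the numbers $e(b)(z_i-z_l)\cdot(z_i-z_l)=|z_i-z_l|Du(z_i,z_l)$. Hence the rigid motion $a(x)=b(x)-e(b)x$ satisfies $\max_i|(u-a)(z_i)|^2\le C_\alpha\sum_{i\ne l}f(z_i,z_l)$. Since $Da=0$,
\[
(u-a)(y)\cdot(y-z_i)=|y-z_i|\,Du(z_i,y)+(u-a)(z_i)\cdot(y-z_i).
\]
Subtracting the identity for $i=0$ from the others bounds $(u-a)(y)\cdot(z_0-z_i)$ for all $i$. Thus $|(u-a)(y)|^2\le C_\alpha\big(\sum_if(z_i,y)+\sum_{i\ne l}f(z_i,z_l)\big)$ for $y\in B'\setminus\om$, and we integrate in $y$.
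\end{proof}

We connect distant points by chains of bonds. Let $B$ be a ball of radius $r\ge\de$ and let $N=\lceil4r/\de\rceil$. The \emph{chain} of $(z,y)\in B^2$ consists of the bonds
\[
b_l=\big(z+\tfrac lN(y-z),\,z+\tfrac{l+1}N(y-z)\big),\qquad l=0,\dots,N-1 .
\]
Given $u$ and $K$, put $V(z,y)=\sum_{b_l\notin K}|Du(b_l)|$. If the chain misses $K$, then $|Du(z,y)|\le V(z,y)$.

\begin{lemma}[Chains]\label{chain}
Let $\beta>0$ and $Q=\{(z,y)\in B^2\mid|y-z|\ge\beta r\}$. For every set $P$ of bonds,
\[
|\{(z,y)\in Q\mid\text{the chain meets }P\}|\le C_\beta r^{n+1}m_\de(P\cap B^2),\qquad
\iint_QV^2\le C_\beta r^{n+2}W_\de(u,K;B).
\]
\end{lemma}

\begin{proof}
On $Q$ the bonds $b_l$ have length in $[\beta\de/5,\de/2]$, where $k_\de\ge c_\beta\de^{-n}$. The linear map $(z,y)\mapsto b_l$ has determinant $N^{-n}$. Hence $\iint_Q\sum_lf(b_l)\le C_\beta(N\de)^{n+1}\int_{B^2}f\,dm_\de$ for all $f\ge0$, and $N\de\le5r$. Take $f=\one_P$ for the first claim. For the second take $f=s[u]^2(1-\one_K)$ and note that $V^2\le N\de^2\sum_lf(b_l)$.
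\end{proof}

\begin{proposition}[Non-local Korn--Poincar\'e inequality]\label{KP}
Let $B$ be a ball of radius $r\ge\de$. For all $u$ and $K$ there are a rigid motion $a$ and $\om\subset B$ with
\[
|\om|\le Cr\,m_\de(K\cap(3B)^2),\qquad\int_{B\setminus\om}|u-a|^2\le Cr^2W_\de(u,K;3B).
\]
\end{proposition}

\begin{proof}
Fix a small $c>0$. If $m_\de(K\cap(3B)^2)>cr^{n-1}$, take $\om=B$. Otherwise we apply Lemma~\ref{anchor} in $3B$ with $A=3B\setminus2B$ and $B'=B$. Let $P$ consist of the pairs at distance less than $\beta r$ and the pairs whose chain meets $K$. By Lemma~\ref{chain}, $|P|$ is small enough if first $\beta<1$ and then $c$ are small. No pair in $A\times B$ is of the first kind, so Lemma~\ref{chain} also gives the two bounds.
\end{proof}

We apply this on a grid of half-open cubes $q$ of diameter $\de$ and center $x_q$. For $\hat q=B_{5\de}(x_q)$ we obtain rigid motions $a_q$ and sets $\om_q\subset\hat q$. Summing over the cubes with $3\hat q\subset U$ gives
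\begin{equation}\label{grid}
\sum_q|\om_q|\le C\de\,m_\de(K\cap U^2),\qquad\sum_q\int_{\hat q\setminus\om_q}|u-a_q|^2\le C\de^2W_\de(u,K;U).
\end{equation}

\section{Separation by broken bonds}\label{sec:sep}

The next result will be used after rescaling. Accordingly, in this section $K_j$ is any symmetric set of bonds, and the cells are any family, possibly empty, of disjoint open convex sets of diameter at most $\de_j$.

\begin{theorem}[Separation]\label{separation}
Let $H$ be a half-space and $\de_j\to0$. Let $u_j:B_3\to\R^n$ be measurable and affine on cells. Suppose that
\[
m_j(K_j\cap B_3^2)\le M,\qquad W_j(u_j,K_j;B_3)\to0,\qquad\min\{|u_j|,1\}\to1-\one_H\ \text{ in measure on }B_3 .
\]
Then there are resolved sets $E_j$ such that
\begin{equation}\label{sepconcl}
|(E_j\triangle H)\cap B_1|+m_j\big(\cut_{B_1}(E_j)\setminus K_j\big)\to0 .
\end{equation}
\end{theorem}

\begin{proof}
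Let $M\ge1$ and fix $\ga>0$. It suffices to make the left side of \eqref{sepconcl} at most $C\ga$ for large $j$. We drop the index $j$, always take $j$ large, and write $W=W_j(u_j,K_j;B_3)$. Choose $\eta=\eta_j>0$ with $\eta\to0$ and $W/\eta^2\to0$.

The parameters $\theta,\La,\beta,L,\sigma_0,N_*$ are chosen in this order, independently of $j$. Let $\alpha=2^{-n-1}$ and $\varpi(\theta)=\sup\{\int_Ak\mid|A|\le2\theta|B_2|\}$. Fix $0<\theta\le2^{-n-3}$ with $M\varpi(\theta)\le\ga$, and put $\La=256C_0/\theta$. We require $L\ge2\La^3$ and $L,N_*\ge M/(\theta\ga)$; further conditions appear in Step 3.

\smallskip\noindent\emph{Step 1: an exceptional set of volume $O(\de)$.}
For grid cubes $q$ that meet $B_2$, let
\[
\om_q'=\hat q\cap\{|u-a_q|>\eta\sqrt\de\}.
\]
By \eqref{grid} and Chebyshev's inequality, $\sum_q|\om'_q|\le C\de(M+W/\eta^2)\le CM\de$. Call $q$ \emph{bad} if $|\om_q'|>\theta|B_{2\de}|$. There are at most $CM\theta^{-1}\de^{1-n}$ bad cubes. Let $F$ be the union of the sets $T_y$, $y\in q$, for which $q$ is bad or $\|u-a_q\|_{T_y}>2C_0\eta$. In the latter case, either $T_y$ is a point of $\om'_q$ or, by \eqref{affine}, at least half of the cell $T_y$ lies in $\om_q'$. Therefore
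\begin{equation}\label{volF}
|F|\le CM\de/\theta .
\end{equation}

\smallskip\noindent\emph{Step 2: choice of the amplitude.}
The intervals $[\lambda/L,\lambda L]$, with $\lambda=L^{-3l}$ and $l=1,\dots,N_*$, are disjoint subsets of $(0,1)$. By the pigeonhole principle we can choose one of these $\lambda$ so that, after dividing $u$, $a_q$ and $\eta$ by $\lambda$, the set
\[
K^*=\Big\{(x,y)\in K\cap B_3^2\ \Big|\ \frac1L\le\Big|u(x)\cdot\frac{y-x}{|y-x|}\Big|\le L\Big\}
\]
satisfies
\begin{equation}\label{pigeon}
m_\de(K^*)+\de^{-1}\big|F\cap\{1/L\le|u|\le L\}\big|\le\frac{CM}{\theta N_*}.
\end{equation}
We keep this normalization. It does not change $\om_q'$, $F$ or $W/\eta^2$. Since $\lambda$ ranges over a finite set, we still have $\eta,W\to0$, and
\begin{equation}\label{nomid}
\big|B_3\cap\{1/L\le|u|\le L\}\big|\to0,\qquad\big|B_3\cap(\{|u|<c\}\triangle H)\big|\to0\quad\text{for each }c\in(0,1].
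\end{equation}

\smallskip\noindent\emph{Step 3: intermediate values force rigidity.}
For $x\in B_2$ consider the balls $B^i(x)=B_{r_i}(x)$, where $r_i=2^{i+1}\de$, $0\le i\le i_*$, and $1/2<r_{i_*}\le1$. We say that a rigid motion $a$ \emph{fits} a ball $B$ of radius $r$ if
\[
\big|B\cap\{|u-a|>\eta\sqrt r\}\big|\le\theta|B|,
\]
and we call $\|a\|_B$ its \emph{amplitude}. Put $\sigma(B)=m_\de(K^*\cap B^2)+\eta^{-2}W_\de(u,K;B)$. We claim that $\beta,L,\sigma_0$ can be chosen so that the following holds.
\begin{itemize}
\item[(A)] Let $B=B^i(x)$ and $r=r_i$. If $\sigma(B)\le\sigma_0r^{n-1}$ and the set $A=B\cap\{1/\La\le|u|\le\La^3\}$ has $|A|\ge\alpha|B|$, then some rigid motion fits $B$.
\end{itemize}
Let $P$ be the set of $(z,y)\in A\times B$ for which, with $\xi=y-z$, at least one of the following holds:
\[
|\xi|<\beta r;\qquad|u(z)\cdot\hat\xi|<2/L;\qquad\text{the chain meets }K^*;\qquad V(z,y)>1/L .
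\]
Since $|u(z)|\ge1/\La$, the second condition holds for a fraction at most $C\La/L$ of the directions. By Lemma~\ref{chain} and $L\eta\le1$,
\[
|P|\le\big(C\beta^n+C\La/L+C_\beta\sigma_0\big)|B|^2 .
\]
The chain of a pair $(z,y)\in(A\times B)\setminus P$ misses all of $K$. Indeed, if $(z',y')$ were its first broken bond, then $|(u(z')-u(z))\cdot\hat\xi|\le V(z,y)\le1/L$. This would give $1/L\le|u(z')\cdot\hat\xi|\le L$, that is, $(z',y')\in K^*$. Hence $|Du|\le V$ off $P$. Choose $\beta$ small, $L$ large, and then $\sigma_0$ small. Lemmas~\ref{anchor} and~\ref{chain} give $a$ and $\om$ with $|\om|\le\theta|B|/2$ and
\[
\int_{B\setminus\om}|u-a|^2\le C_\beta r^2W_\de(u,K;B)\le C_\beta\sigma_0\eta^2r|B|\le\tfrac12\theta\eta^2r|B| .
\]
Chebyshev's inequality proves (A).

From the balls $B^i(x)$ with $\sigma(B^i(x))>\sigma_0r_i^{n-1}$, select a finite disjoint family whose triples cover them all, and let $Z$ be the union of these triples. The selected radii satisfy $\sum r^{n-1}\le\sigma(B_3)/\sigma_0$. By \eqref{pigeon} we may take $N_*$ so large that
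\begin{equation}\label{volZ}
|Z|+\de^{-1}\big|\{y\in Z\mid\dist(y,\R^n\setminus Z)<2\de\}\big|\le\ga .
\end{equation}
For $x\in B_2\setminus Z$, the first hypothesis of (A) holds at every scale.

\smallskip\noindent\emph{Step 4: propagation across scales.}
Let $Y$ be the set of $x\in B_2$ such that $\{1\le|u|\le\La\}$ fills at least half of some $B^i(x)$. Let $\ell(x)$ be the fraction of $B^0(x)$ on which $|u|<1$, and set
\[
G=\{x\in B_2\setminus(Y\cup Z)\mid\ell(x)>2\theta\}.
\]
We claim the following for $x\in G$.
\begin{itemize}
\item[(B)] No $B^i(x)$ is fitted with amplitude in $[1/8,\La^2]$, and $B^0(x)$ is not fitted with amplitude at least $1/8$.
\item[(C)] No point of $Y$ lies within distance $2\de$ of $x$.
\end{itemize}
Write $B^i=B^i(x)$, and let $a_i$ fit $B^i$ with amplitude $p_i$. We make four observations, all based on \eqref{affine}.
\begin{enumerate}[(i)]
\item Suppose $1/16\le p_i\le2\La^2$. In each of $B^i$ and $\frac12B^i$, the set $\{|a_i|\le2/\La\}$ fills a fraction at most $64C_0/\La\le1/4$, and $\{|u-a_i|>\eta\}$ fills a fraction at most $2^n\theta\le1/8$. So $\{1/\La\le|u|\le\La^3\}$ fills at least half of both balls. By \eqref{nomid}, $i<i_*$. By (A), $B^{i+1}$ is fitted, and so is $B^{i-1}$ if $i>0$.
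\item If $a_{i+1}$ fits $B^{i+1}$, then $|a_i-a_{i+1}|\le3\eta\sqrt{r_i}$ on at least half of $B^i$. Hence
\[
p_i-C\eta\sqrt{r_i}\le p_{i+1}\le2p_i+C\eta .
\]
\item We have $p_i\notin[8C_0,\La/2]$. Otherwise $2\le|a_i|\le\La/2$ on three quarters of $B^i$, and then $x\in Y$.
\item If $i=0$, then $p_0\le\La/2$. Otherwise $\ell(x)\le\theta+4C_0/\La\le2\theta$.
\end{enumerate}
By (ii), amplitudes at consecutive scales cannot lie on opposite sides of the gap in (iii). Note also that $\sum_i\sqrt{r_i}\le C$.

If $1/8\le p_i<8C_0$, then (i)--(iii) show inductively that all larger balls are fitted, with amplitudes in $[1/8-C\eta,8C_0)$. At the scale $i_*$ this contradicts (i). If $\La/2<p_i\le\La^2$, then in the same way all smaller balls are fitted, with amplitudes in $(\La/2,\La^2+C\eta]$. This contradicts (iv). Together with (iii) and (iv), these two cases prove (B).

To prove (C), suppose that $|y-x|\le2\de$ and that $\{1\le|u|\le\La\}$ fills half of $B^i(y)$. By \eqref{nomid}, $i<i_*$. The same set fills a fraction at least $\alpha$ of $B^{i+1}(x)$, so by (A) some $a$ fits this ball. On a fraction at least $\alpha-\theta\ge\alpha/2$ of it we have $1/2\le|a|\le2\La$. By \eqref{affine} the amplitude lies in $[1/2,4C_0\La/\alpha]$, which contradicts (B).

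\smallskip\noindent\emph{Step 5: the separating set.}
Define the resolved set
\[
E=\{x\mid T_x\cap G\ne\emptyset,\ \|u\|_{T_x}<1\}.
\]
By \eqref{nomid}, $|(E\setminus H)\cap B_1|\to0$ and $\ell\to1$ in $L^1(H\cap B_1)$. The maximal inequality and \eqref{nomid} give $|Y|\to0$. If $\|u\|_{T_x}\ge1$ on a cell, then $|u|\ge1/(2C_0)$ on half of it, so $|\{x\in H\cap B_1\mid\|u\|_{T_x}\ge1\}|\to0$. With \eqref{volZ} we obtain $|(E\triangle H)\cap B_1|\le2\ga$.

By symmetry, it remains to estimate the measure of the unbroken bonds $(x,y)\in B_1^2$ with $x\in E$ and $y\notin E$. Pick $x'\in T_x\cap G$, so that $|y-x'|<2\de$. The bonds with $y\in Z$ have measure at most $\ga$, by \eqref{volZ}. By (C), $y\notin Y$. For the remaining bonds, therefore,
\[
\text{(I)}\quad\|u\|_{T_y}\ge1,\qquad\text{or}\qquad\text{(II)}\quad|u(y)|<1\ \text{ and }\ \ell(y)\le2\theta .
\]
Suppose that the cube $q\ni y$ is not bad. Then $a_q$ fits $B^0(x')\subset\hat q$, with amplitude less than $1/8$ by (B). Since $\hat q\subset4B^0(x')$, we get $\|a_q\|_{\hat q}\le1/2$. Thus $\ell(y)\ge1-\theta$, which excludes (II), while (I) gives $\|u-a_q\|_{T_y}\ge1/2$. We conclude that $y\in F$ in case (I), and that $y$ lies in a bad cube in case (II).

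Consider case (I). By \eqref{affine}, the points $y$ with $|u(y)|<1/L$ have volume at most $C_0|F|/L$. Those with $1/L\le|u(y)|\le L$ are controlled by \eqref{pigeon}. If $|u(y)|>L$, then $|u(y)\cdot\hat\xi|>2$ outside a fraction $C/L$ of the directions $\hat\xi$. Since $|u(x)|<1$, a bond in one of these remaining directions has $|s[u]|\ge1/\de$, and the unbroken bonds with this property have measure at most $\de W$. By \eqref{volF}, the total in case (I) is at most
\[
\frac{CM}{\theta L}+\frac{CM}{\theta N_*}+\de W\le C\ga .
\]

In case (II), the bad cube $q$ lies in $B^0(y)$, so $|q\cap\{|u|<1\}|\le2\theta|B_{2\de}|$. For each such $y$, the point $x$ ranges over a subset of $B^0(y)\cap\{|u|<1\}$, on which the integral of $k_\de(\cdot-y)$ is at most $\varpi(\theta)$. The total is at most
\[
\de^{-1}\cdot CM\theta^{-1}\de^{1-n}\cdot\theta\de^n\cdot\varpi(\theta)=CM\varpi(\theta)\le C\ga.\qedhere
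\]
\end{proof}

\section{Analysis of the vanishing horizon limit}\label{sec:limit}

We return to the setting of Section~\ref{sec:form}, and first say when a sequence of sets of broken bonds has created a crack.

\begin{definition}[Severed crack]
For $x\in\R^n$ and a unit vector $\nu$, let $H=\{y\mid(y-x)\cdot\nu<0\}$ and
\[
d_j(x,\nu,\rho)=\inf_{E\text{ resolved}}\Big\{\rho^{-n}|(E\triangle H)\cap B_\rho(x)|+\rho^{1-n}m_j\big(\cut_{B_\rho(x)}(E)\setminus K_j\big)\Big\}.
\]
The sequence $(K_j)$ \emph{severs} the crack $\Sigma$ if
\begin{equation}\label{sever}
\lim_{\rho\to0}\limsup_{j\to\infty}d_j(x,\nu_\Sigma(x),\rho)=0\qquad\text{for $\Hn$-a.e. }x\in\Sigma .
\end{equation}
\end{definition}

Taking complements shows that the orientation of $\nu_\Sigma$ is irrelevant. The property is preserved when we pass to a subsequence or enlarge $K_j$. A countable union of severed cracks is severed, provided it has finite measure.

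\begin{lemma}[Properties of severed cracks]\label{sevprop}
Let $\Sigma$ be a crack.
\begin{enumerate}[\rm(a)]
\item If $K_j\supset K[\Sigma]$, then $(K_j)$ severs $\Sigma$.
\item If $(K_j)$ severs $\Sigma$ and $\mu_j[K_j]\wstar\mu$, then $\mu\ge G_c\Hn|_\Sigma$. Hence $G_c\Hn(\Sigma)\le\liminf_j\kappa m_j(K_j)$ whenever $(K_j)$ severs $\Sigma$.
\item If $(K_j)$ severs $\Sigma$, then for $\Hn$-a.e.\ $x\in\Sigma\cap\partial\Om$, with $\nu_\Sigma$ the outer normal, \eqref{sever} remains true when the infimum is restricted to $E\subset\Om$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a.e.\ $x\in\Sigma$ there is a Lipschitz hypersurface $\mathcal M$ through $x$, with tangent plane $\nu_\Sigma(x)^\perp$ at $x$, such that $\Hn((\mathcal M\setminus\Sigma)\cap B_\rho(x))=o(\rho^{n-1})$. If $x\in\partial\Om$ we take $\mathcal M=\partial\Om$. Let $E$ be the appropriate side of $\mathcal M$. For small $\rho$, the set $\cut_{B_\rho(x)}(E)\setminus K[\Sigma]$ is contained in $K[(\mathcal M\setminus\Sigma)\cap B_\rho(x)]$, and Lemma~\ref{elem}(a) applies. To make $E$ resolved we change it on a set of volume $O(h_j)$, which changes the measure of its cut by $O(h_j/\de_j)$.

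(b) Fix a point $x$ at which \eqref{sever} holds, and write $\nu=\nu_\Sigma(x)$. Let $\phi\in C_c^\infty(B_1;[0,1])$ and $\phi_\rho=\phi((\cdot-x)/\rho)$. For small $\de$ and every $E$,
\[
m_\de(\cut_{B_\rho(x)}(E))\ge\int_{B_1}k(\xi)\Big|\int_E\frac{\phi_\rho(y-\de\xi)-\phi_\rho(y)}\de\,dy\Big|\,d\xi .
\]
Replacing $E$ by $H$ changes the right side by at most $C_\phi\rho^{-1}|(E\triangle H)\cap B_\rho(x)|$. For $E=H$ it tends to $c_k\rho^{n-1}\int_{\nu^\perp}\phi\,d\Hn$. Therefore
\[
\rho^{1-n}\mu\big(\overline{B_\rho(x)}\big)\ge G_c\int_{\nu^\perp}\phi\,d\Hn-C_\phi\limsup_jd_j(x,\nu,\rho).
\]
Let $\rho\to0$ and then $\phi\uparrow\one_{B_1}$. Since $\Sigma$ has density one at almost all of its points, differentiation of $\mu$ with respect to $\Hn|_\Sigma$ gives the claim.

(c) Let $\partial\Om$ have a tangent plane at $x$. Near $x$, in suitable coordinates, $\R^n\setminus\Om$ is the epigraph $U=\{y_n\ge f(y')\}$ of a Lipschitz function. If $\xi$ lies in a small ball $\Xi$ around $e_n/4$, translation by $\de\xi$ increases $y_n-f(y')$ by at least $\de/8$. Hence $U+\de\xi\subset U$. Moreover, for an integer $p$ depending on $\Om$, the layer $U_\de$ of points of $U$ within distance $\de$ of its complement lies in $U\setminus(U+p\de\xi)$.

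Let $\psi=\phi\one_E$, where $0\le\phi\le1$, $\phi=1$ on $B_\rho(x)$, $\phi=0$ outside $B_{3\rho/2}(x)$, and $|\nabla\phi|\le C/\rho$. Then
\[
|E\cap U_\de\cap B_\rho(x)|\le\int_U\big(\psi(y)-\psi(y+p\de\xi)\big)dy\le p\int_U|\psi(y)-\psi(y+\de\xi)|\,dy .
\]
Average over $\xi\in\Xi$, where $k\ge c$. Bonds with both ends outside $\Om$ are unbroken, so for small $\de=\de_j$
\[
\de^{-1}|E\cap U_\de\cap B_\rho(x)|\le C\,m_j\big(\cut_{B_{2\rho}(x)}(E)\setminus K_j\big)+C\rho^{-1}|(E\setminus\Om)\cap B_{2\rho}(x)| .
\]
Every bond in $\cut_{B_\rho(x)}(E\cap\Om)\setminus\cut(E)$ has an end in $E\cap U_\de\cap B_\rho(x)$. Also $|(H\triangle\Om)\cap B_{2\rho}(x)|=o(\rho^n)$. Using $E\cap\Om$, we see that the restricted infimum at radius $\rho$ is at most $Cd_j(x,\nu,2\rho)+o(1)$ for large $j$, where $o(1)\to0$ as $\rho\to0$.
\end{proof}

\begin{proposition}[Compactness]\label{compact}
Let $g_j\to g$ in $H^1$, let $u_j\in X_j(g_j)$, and assume $\sup_j\En_j(u_j,K_j)<\infty$. Then there is $u\in\Ad(g)$ such that, along a subsequence, $S_j[u_j,K_j]\rightharpoonup S_0[u]$ in $\Vs$ and $(K_j)$ severs $J_u$.
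\end{proposition}

\begin{proof}
\emph{Step 1: a local field.}
By Lemma~\ref{elem}(b), $W_j(u_j,K_j;\R^n)\le C$. Use \eqref{grid} with $U=\R^n$ and $\de=\de_j$. At most $C\de^{1-n}$ cubes have $|\om_q|>|B_\de|/4$. Let $Y_j$ be the union of the closed balls $\overline{B_\de(x_q)}$ over these cubes. Take a smooth partition of unity $\varphi_q$, supported in $B_\de(x_q)$, with $|\nabla\varphi_q|\le C/\de$. Set
\[
v_j=(1-\one_{Y_j})\sum_q\varphi_qa_q,\qquad\om_j=Y_j\cup\bigcup_q\om_q,\qquad r_j=\de^{-1}(1-\one_{\om_j})(u_j-v_j).
\]
On $q\setminus Y_j$ we have $v_j-a_q=\sum_{q'}\varphi_{q'}(a_{q'}-a_q)$. For each $q'$ that contributes, $B_\de(x_q)$ lies in $\hat q\cap\hat q'$, and half of it avoids $\om_q\cup\om_{q'}$. By \eqref{affine},
\[
\de^n\|a_q-a_{q'}\|^2_{B_\de(x_q)}\le C\int_{\hat q\setminus\om_q}|u_j-a_q|^2+C\int_{\hat q'\setminus\om_{q'}}|u_j-a_{q'}|^2 .
\]
Thus \eqref{grid} gives
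\[
\|e(v_j)\|_{L^2}+\Hn(J_{v_j})+\|r_j\|_{L^2}\le C,\qquad|\om_j|\le C\de .
\]
In particular $u_j-v_j\to0$ in measure.

Apply Theorem~\ref{CC} to $v_j$, and call the limit $u$. If $|P_l\setminus\Om|>0$, then $a_j^l$ converges in measure on $P_l\setminus\Om$, and hence converges to a rigid motion $a$. So there is exactly one such $l$. Replacing $u$ by $u+a\one_{P_l}$ and $a_j^l$ by $0$, we obtain $u\in\Ad(g)$. For every $l$, $u_j-a_j^l\to u$ in measure on $P_l$.

\smallskip\noindent\emph{Step 2: the strains.}
Discard the pairs $(x,\xi)$ for which the bond $(x,x+\de\xi)$ is broken, has an end in $\om_j$, or has $\dist(x,Y_j)\le\de$. They have measure $O(\de)$. For the other pairs with $x\in\Om$,
\[
S_j[u_j,K_j](x,\xi)=\int_0^1e(v_j)(x+r\de\xi)\hat\xi\cdot\hat\xi\,dr+\big(r_j(x+\de\xi)-r_j(x)\big)\cdot\frac{\xi}{|\xi|^2}.
\]
Test with a continuous function compactly supported in $\Om\times(B_1\setminus\{0\})$. All three terms are bounded in $L^2$ on its support, so the discarded pairs do not contribute in the limit. Moving the translations onto the test function shows that the first term on the right converges to $S_0[u]$ and the second to zero. The strains are bounded in $\Vs$ and vanish for $\dist(x,\Om)\ge\de$, so weak convergence follows.

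\smallskip\noindent\emph{Step 3: the jump set.}
Along a subsequence, the bounded measures
\[
A\mapsto m_j(K_j\cap(A\times\R^n))+\iint_{(A\times\R^n)\setminus K_j}k_{\de_j}(x-y)\,s[u_j]^2\,dx\,dy
\]
converge weakly$^*$ to a finite measure $\sigma$. For $\Hn$-a.e.\ $x\in J_u$ the following hold, with $\nu=\nu_u(x)$. First, $\sigma(\overline{B_\rho(x)})=O(\rho^{n-1})$, by \cite[Theorem 2.56]{AFP}. Second, one set $P_l$ has density one at $x$ relative to the half-space $H=\{y\mid(y-x)\cdot\nu<0\}$. This follows from \cite[Theorem 4.17]{AFP}, since the normals of two rectifiable sets agree up to sign a.e.\ on their intersection.

Fix such a point, let $u^-$ be the limit of $u$ from $H$, and put
\[
w_j=2\,\frac{u_j-a_j^l-u^-(x)}{|u^+(x)-u^-(x)|}.
\]
Then $\min\{|w_j|,1\}$ converges in measure to a function $f$. It equals $\min\{2|u-u^-(x)|/|u^+(x)-u^-(x)|,1\}$ on $P_l$, and $1$ elsewhere. As $\rho\to0$, $f(x+\rho\,\cdot)\to1-\one_{H-x}$ in measure on $B_3$.

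Suppose that \eqref{sever} fails at $x$. Then there are $\rho_i\to0$ such that, for each $i$, $d_j(x,\nu,\rho_i)\ge c>0$ for arbitrarily large $j$. Rescaling $B_{3\rho}(x)$ to $B_3$ replaces $\de$ by $\de/\rho$, multiplies $m_\de$ by $\rho^{1-n}$, and multiplies $W_\de$ by $\rho^{2-n}$. Choose such indices $j_i$ large enough. The fields $w_{j_i}(x+\rho_i\,\cdot)$ are affine on the rescaled cells, their elastic energies are $O(\rho_i)$, and their broken bonds have bounded measure. They satisfy all the hypotheses of Theorem~\ref{separation}, which gives $d_{j_i}(x,\nu,\rho_i)\to0$. This is a contradiction.
\end{proof}

We now show that a severed crack can be reused at no cost, for any jump.

\begin{proposition}[Transfer of jumps]\label{transfer}
Suppose that $(K_j)$ severs $\Sigma$, that $g_j\to g$ in $H^1$, and that $v\in\Ad(g)$. Then
\[
\limsup_j\ \inf_{w\in X_j(g_j),\ K'\supset K_j}\big\{W_j(w,K')+\kappa m_j(K'\setminus K_j)\big\}\le W_0(v)+G_c\Hn(J_v\setminus\Sigma).
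\]
\end{proposition}

\begin{proof}
Fix $\ga\in(0,1/4)$ and put $\Sigma'=\Sigma\cap J_v$. For a ball $B=B_\rho(x)$ with $x\in\Sigma'$, let $\zeta(y)=(y-x)\cdot\nu_\Sigma(x)$ and $R^\pm=B\cap\{\pm\zeta>\ga\rho\}$. On $\partial\Om$ we use the outer normal. By Theorem~\ref{CCS}, Korn's inequality and Sobolev extension, there are $v^\pm\in H^1$ and $\om^\pm\subset R^\pm$ such that $v^\pm=v$ on $R^\pm\setminus\om^\pm$ and
\[
\Per(\om^\pm)\le C_\ga\Hn(J_v\cap R^\pm),\qquad\int_B|e(v^\pm)|^2\le C_\ga\int_B|e(v)|^2 .
\]
Here $C_\ga\ge1$ does not depend on $B$.

\smallskip\noindent\emph{Step 1: covering.}
Choose an open set $O$ with $\Sigma'\subset O\subset\Om'$ and $C_\ga\int_O(|e(v)|^2+|e(g)|^2)\le\ga$. For a.e.\ $x\in\Sigma'$ and all small $\rho$ we have $B\subset O$ and
\[
\Hn(\Sigma'\cap B)\ge c\rho^{n-1},\qquad\Per(\om^\pm)\le\ga\rho^{n-1},\qquad\limsup_jd_j(x,\nu_\Sigma(x),\rho)<\ga^2 .
\]
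If $x\in\Om$ we also require $B\subset\Om$. If $x\in\partial\Om$ we require $R^-\subset\Om$ and $R^+\cap\Om=\emptyset$. In that case we take $v^+=g$ and $\om^+=\emptyset$, and we restrict the infimum in $d_j$ to $E\subset\Om$, as Lemma~\ref{sevprop}(c) permits. By the Vitali--Besicovitch theorem, finitely many such balls with disjoint closures cover $\Sigma'$ up to measure $\ga$. Their radii satisfy $\sum\rho^{n-1}\le C\Hn(\Sigma)$.

\smallskip\noindent\emph{Step 2: the competitor.}
Fix one of the balls and a large $j$, and let $E$ be a set that realizes $d_j<\ga^2$. For $b\in(\ga\rho,2\ga\rho)$ put
\[
E'=B\cap\big((E\cap\{\zeta<b\})\cup\{\zeta<-b\}\big).
\]
A bond in $\cut_B(E')\setminus\cut_B(E)$ crosses $\{|\zeta|=b\}$ and has an end in $(E\triangle\{\zeta<0\})\cap B$. A given bond crosses $\{|\zeta|=b\}$ for a fraction at most $\de_j/(\ga\rho)$ of the values of $b$. By Lemma~\ref{elem}(a) we can thus choose $b$ so that
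\[
m_j(\cut_B(E')\setminus K_j)\le3\ga\rho^{n-1}.
\]
In each ball set $v_j=v^-$ on $E'$ and $v_j=v^+$ on $B\setminus E'$. Outside the balls set $v_j=v$. Then $v_j=g$ outside $\Om$, since $E'\subset\Om$ and $v^+=g$ in the boundary balls. Inside a ball, $v_j=v$ outside $\om^+\cup\om^-\cup\{|\zeta|\le2\ga\rho\}$.

Let $K'_j$ be the union of $K_j$ and the following bonds of $\Bd$.
\begin{enumerate}[(i)]
\item For each ball, the bonds in $\cut_B(E')$.
\item For each ball, the bonds in $\cut(B)$ whose inner end lies in $\om^+\cup\om^-\cup\{|\zeta|\le2\ga\rho\}$. Their measure is at most $\Per(\om^+)+\Per(\om^-)+C\ga\rho^{n-1}$.
\item The bonds in $K[J_v]$ with an end outside all the balls. Their segments meet $J_v$ within distance $\de_j$ of the complement of the balls, so their measure is at most $c_k(\Hn(J_v\setminus\Sigma)+\ga)+o(1)$.
\end{enumerate}
It follows that
\[
\limsup_j\kappa m_j(K_j'\setminus K_j)\le G_c\Hn(J_v\setminus\Sigma)+C\ga(1+\Hn(\Sigma)).
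\]
On an unbroken bond contained in a ball, $v_j$ equals $v^+$ at both ends or $v^-$ at both ends. By Lemma~\ref{elem}(b) and the choice of $O$, these bonds carry elastic energy at most $2\ga$. Every other unbroken bond lies outside $K[J_v]$, and $v_j=v$ at both of its ends. By Lemma~\ref{elem}(c), $\limsup_jW_j(v_j,K'_j)\le W_0(v)+2\ga$.

\smallskip\noindent\emph{Step 3: admissibility.}
Since $E$ is resolved, $v_j$ equals $v$ or one of the fields $v^\pm$ on each cell that misses the spheres $\partial B$ and the sets $B\cap\{|\zeta|=b\}$. The other cells have volume $O(h_j)$. Apply Lemma~\ref{disc}, and take $w=\bar v_j+\Pi_j(g_j-g)$ and $K'=K'_j\cup\bar K_j$. By Lemma~\ref{elem}(d) both upper bounds are preserved. Finally let $\ga\to0$.
\end{proof}

\section{Asymptotic compatibility}\label{sec:ac}

We begin by relating the scheme to Problem~\ref{NL}. For a partition $(t_i)$, let $\tau_g=\max_i\int_{t_i}^{t_{i+1}}\|\dot g\|_{H^1}\,dt$. It tends to zero with the time step, uniformly for $g$ in a compact subset of $\Gs$. In this section constants may depend on $\Ga_0$ and on a bound for $\|g\|_\Gs$.

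\begin{lemma}[Interpolation in time]\label{interp}
Let $u^i\in X_h(g(t_i))$ and $K[\Ga_0]\subset K^0\subset\dots\subset K^N$ be arbitrary, and define $(u,K)$ by \eqref{interpolant}. If \eqref{S} holds at the nodes with tolerance $\ep\le1$, then it holds at all times with tolerance $\ep+C\tau_g$, and the difference of the two sides of \eqref{E} is constant on each $[t_i,t_{i+1})$. In particular, if $\sum_i\ep_i\le1$, a solution of Problem~\ref{scheme} solves Problem~\ref{NL} with tolerance $\sum_i\ep_i+C\tau_g$.
\end{lemma}

\begin{proof}
Comparison with $(\Pi_hg(t_i),K^i)$ gives $W_\de(u^i,K^i)\le C$. So, at a time $t\in[t_i,t_{i+1})$, only competitors with $W_\de\le C$ matter in \eqref{S}. Adding $\pm\Pi_h(g(t)-g(t_i))$ to such a field changes its energy by at most $C\tau_g$, by Lemma~\ref{elem}(d). This proves the first claim. The second follows by differentiating $\|S(t)\|^2$, since $S(t)$ vanishes on broken bonds.

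In Problem~\ref{scheme}, the pair $(u^i,K^i)$ minimizes $\En_\de$ up to $\ep_i$ among all admissible pairs with $K\supset K^{i-1}$. Hence \eqref{S} holds at $t_i$ with tolerance $\ep_i$. Comparison with the left limit of \eqref{interpolant} shows that the energy jumps upward by at most $\ep_i$ at $t_i$.
\end{proof}

\begin{lemma}[Consequences of stability]\label{lower}
Let $u(t)\in\Ad(g(t))$ and nondecreasing cracks $\Ga(t)\supset J_{u(t)}$ satisfy \eqref{S0}. Then $t\mapsto S_0[u(t)]$ is bounded, and it is continuous wherever $t\mapsto\Hn(\Ga(t))$ is. Moreover, the inequality ``$\ge$'' holds in \eqref{E0}.
\end{lemma}

\begin{proof}
Comparison with $g(t)$ gives the bound. Let $r<t$ and $w=g(t)-g(r)$. Testing \eqref{S0} at time $r$ with $u(t)-w$ gives
\begin{equation}\label{twotimes}
\En_0(u(r),\Ga(r))\le\En_0(u(t),\Ga(t))-2\langle S_0[u(t)],S_0[w]\rangle+W_0(w).
\end{equation}
The field $u(t)$ minimizes $W_0$ on the affine space $\{v\in\Ad(g(t))\mid J_v\subset\Ga(t)\}$, which contains $u(r)+w$. By orthogonality and \eqref{twotimes},
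\[
W_0(u(r)+w-u(t))=W_0(u(r)+w)-W_0(u(t))\le G_c\Hn(\Ga(t)\setminus\Ga(r))+C\|w\|_{H^1}.
\]
This proves the continuity, which thus holds outside a countable set. Now sum \eqref{twotimes} over a partition of $[0,t]$ and let its step tend to zero. The terms $W_0(w)$ add up to at most $C\tau_g$, and the other sum converges to the integral in \eqref{E0} by dominated convergence.
\end{proof}

We can now prove the main result.

\begin{theorem}[Convergence to Griffith crack growth]\label{main}
Assume \eqref{regime}, where $h_j=0$ is allowed. Let $g_j\to g$ in $\Gs$, and let $(u_j,K_j)$ solve Problem~\ref{NL} with data $g_j$ and tolerances tending to zero. Then there are a subsequence, independent of time, and a solution $(u,\Ga)$ of Problem~\ref{L} with datum $g$ such that, for every $t\in[0,1]$,
\begin{equation}\label{conv}
S_j[u_j(t),K_j(t)]\to S_0[u(t)]\ \text{ strongly in }\Vs,\qquad\mu_j[K_j(t)]\wstar G_c\Hn|_{\Ga(t)} .
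\end{equation}
In particular, the elastic and the dissipated energies converge separately at every time. The conclusion applies to solutions of Problem~\ref{scheme} whenever the time step and $\sum_i\ep_i$ tend to zero, at any rate relative to $\de_j$ and $h_j$.
\end{theorem}

\begin{proof}
The last assertion follows from the first and Lemma~\ref{interp}. Write $S_j(t)$, $W_j(t)$ and $\En_j(t)$ for the strain, the elastic energy and the total energy of $(u_j(t),K_j(t))$. Testing \eqref{S} with $\Pi_jg_j(t)$ gives $W_j(t)\le C$ and $\En_j(0)\le C$. Then \eqref{E} gives $\En_j(t)\le C$.

\smallskip\noindent\emph{Step 1: the limit crack.}
Call a crack \emph{maximal at $t$} if it is severed by $(K_j(t))$ and contains every crack severed by a subsequence of $(K_j(t))$. This property passes to subsequences. We first show that, for fixed $t$, a maximal crack exists along a subsequence.

For an infinite set $\mathcal N$ of indices, let $\mathfrak s(\mathcal N)$ be the supremum of $\Hn(\Sigma)$ over the cracks severed along some infinite subset of $\mathcal N$. By Lemma~\ref{sevprop}(b), $\mathfrak s(\mathcal N)\le C$. Starting from the set $\mathcal N_1$ of all indices, choose $\mathcal N_{l+1}\subset\mathcal N_l$ and $\Sigma_l$, severed along $\mathcal N_{l+1}$, with $\Hn(\Sigma_l)\ge\mathfrak s(\mathcal N_l)-1/l$. The diagonal sequence severs every finite union of the $\Sigma_l$. So $\Ga(t)=\bigcup_l\Sigma_l$ has measure at most $C$ and is severed too. If a further subsequence severs $\Sigma$, then
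\[
\Hn(\Ga(t)\cup\Sigma)\le\mathfrak s(\mathcal N_l)\le\Hn(\Ga(t))+1/l\qquad\text{for all }l .
\]
Hence $\Ga(t)$ is maximal.

By diagonalization we obtain maximal cracks for all $t$ in a countable dense set $D$ containing $0$ and $1$. They increase with $t$, because $K_j(t)$ does. The one-sided limits of $\Hn(\Ga(\cdot))$ along $D$ differ at only countably many times, and another diagonalization gives maximal cracks at those times. At any remaining time put $\Ga(t)=\bigcup_{r\in D,\,r<t}\Ga(r)$. This crack is severed by $(K_j(t))$. Any crack severed by a subsequence lies in $\bigcap_{r\in D,\,r>t}\Ga(r)$, which contains $\Ga(t)$ and has the same measure. Thus, along one subsequence, $\Ga(t)$ is maximal at every $t$. It is nondecreasing, and it contains $\Ga_0$ by Lemma~\ref{sevprop}(a).

\smallskip\noindent\emph{Step 2: stability and the strains.}
Fix $t$. By Proposition~\ref{compact}, every subsequence has a further subsequence along which $S_j(t)\rightharpoonup S_0[u]$ for some $u\in\Ad(g(t))$. By maximality, $J_u\subset\Ga(t)$. For every $v\in\Ad(g(t))$, \eqref{S} and Proposition~\ref{transfer} give
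\[
W_0(u)\le\liminf_jW_j(t)\le\limsup_jW_j(t)\le W_0(v)+G_c\Hn(J_v\setminus\Ga(t)).
\]
This is \eqref{S0}. The choice $v=u$ shows that the convergence is strong. Moreover, $u$ minimizes $W_0$ on $\{v\in\Ad(g(t))\mid J_v\subset\Ga(t)\}$, so by strict convexity $S_0[u]$ does not depend on the subsequence. Let $u(t)$ be any such limit. Then the first convergence in \eqref{conv} holds along the whole sequence of Step 1. We write $\En_0(t)=\En_0(u(t),\Ga(t))$.

\smallskip\noindent\emph{Step 3: the initial time.}
Apply Proposition~\ref{transfer} to the sets $K[\Ga_0]$, which sever $\Ga_0$. Together with \eqref{S} at $t=0$ and Lemmas~\ref{elem}(a) and~\ref{sevprop}(b), it gives
\[
\En_0(0)\le\liminf_j\En_j(0)\le\limsup_j\En_j(0)\le\En_0(v,\Ga_0\cup J_v)\qquad\text{for all }v\in\Ad(g(0)).
\]
This is the initial condition of Problem~\ref{L}. The choice $v=u(0)$ shows that $\En_j(0)\to\En_0(0)$.

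\smallskip\noindent\emph{Step 4: energy balance.}
By Step 2, Lemma~\ref{elem}(d) and dominated convergence, the integrals in \eqref{E} converge to the one in \eqref{E0}. Using Lemma~\ref{sevprop}(b), then \eqref{E}, and then Lemma~\ref{lower}, we find
\[
\En_0(t)\le\liminf_j\En_j(t)\le\limsup_j\En_j(t)\le\En_0(0)+2\int_0^t\langle S_0[u(r)],S_0[\dot g(r)]\rangle\,dr\le\En_0(t).
\]
So \eqref{E0} holds, and the total mass of $\mu_j[K_j(t)]$ tends to $G_c\Hn(\Ga(t))$. By Lemma~\ref{sevprop}(b), every weak$^*$ limit point of these measures dominates $G_c\Hn|_{\Ga(t)}$, and therefore equals it.
\end{proof}

\begin{remark}
The displacements themselves need not converge, since a piece that has broken off may move freely. The proof of Proposition~\ref{compact} shows that this is the only obstruction. For each $t$, along a further subsequence, $u_j(t)$ minus a piecewise rigid motion that vanishes outside $\Om$ converges in measure. The limit has strain $e(u(t))$, and its jump set lies in $\Ga(t)$.
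\end{remark}

The class of limits in Theorem~\ref{main} cannot be made smaller.

\begin{theorem}[Recovery of all local evolutions]\label{converse}
Assume \eqref{regime}, and let $(u,\Ga)$ solve Problem~\ref{L} with datum $g$. Then there are solutions $(u_j,K_j)$ of Problem~\ref{NL}, with datum $g$ and tolerances tending to zero, such that \eqref{conv} holds for every $t$.
\end{theorem}

\begin{proof}
Fix a partition $(t_i)$. Apply Lemma~\ref{disc} to each $u(t_i)$ to obtain $u_j^i\in X_j(g(t_i))$ and $\bar K_j^i$. Set $K_j^i=K[\Ga(t_i)]\cup\bar K_j^0\cup\dots\cup\bar K_j^i$, and define $(u_j,K_j)$ by \eqref{interpolant}. By Lemmas~\ref{elem} and~\ref{sevprop}, \eqref{conv} holds at the nodes.

Let $(v_j,K'_j)$ be competitors in \eqref{S} at time $t_i$, with bounded energy. Put $\Sigma=\Ga(t_i)$ if $i>0$, and $\Sigma=\Ga_0$ if $i=0$. Along a subsequence that realizes the lower limit of the energies, Proposition~\ref{compact} and Lemma~\ref{sevprop} give $v\in\Ad(g(t_i))$ with
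\[
\liminf_j\En_j(v_j,K_j')\ge\En_0(v,\Sigma\cup J_v)\ge\En_0(u(t_i),\Ga(t_i))=\lim_j\En_j(u^i_j,K_j^i).
\]
So \eqref{S} holds at the nodes with tolerances tending to zero.

For $t\in[t_i,t_{i+1})$ the strains converge to $S_0[\tilde u(t)]$, where $\tilde u(t)=u(t_i)+g(t)-g(t_i)$. By Lemma~\ref{interp} and \eqref{E0}, $(u_j,K_j)$ solves Problem~\ref{NL} with tolerance at most
\begin{equation}\label{tol}
C\tau_g+2\int_0^1\|S_0[u(t)-\tilde u(t)]\|\,\|S_0[\dot g(t)]\|\,dt+o(1)\qquad\text{as }j\to\infty .
\end{equation}

Now take nested partitions whose union is dense and contains all discontinuities of $\Hn(\Ga(\cdot))$. For each $t$, with $t_i$ the last node not exceeding $t$, we have $\Hn(\Ga(t)\setminus\Ga(t_i))\to0$ as the partition is refined. By Lemma~\ref{lower}, also $S_0[u(t_i)]\to S_0[u(t)]$. Thus the first two terms of \eqref{tol} tend to zero. Refine the partition so slowly with $j$ that the last term tends to zero as well, and that \eqref{conv} holds uniformly over the nodes; weak$^*$ convergence is metrizable on bounded sets. Between nodes $K_j$ is constant and the strain varies by at most $C\tau_g$. Hence \eqref{conv} holds for every $t$.
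\end{proof}

\section{Optimal control}\label{sec:oc}

Let $I_0$ be the infimum in the local version of Problem~\ref{OC}. Let $I_j(\ep)$ be the infimum in the non-local version, with parameters $(\de_j,h_j)$ and tolerance $\ep$.

\begin{theorem}[Convergence of optimal controls]\label{control}
The local control problem has a solution. Given a sequence satisfying \eqref{regime}, there are $\bar\ep_j\to0$ such that the following holds whenever $\ep_j\ge\bar\ep_j$ and $\ep_j\to0$. We have $I_j(\ep_j)\to I_0$. Moreover, if $(g_j,u_j,K_j)$ are admissible with tolerance $\ep_j$ and have cost at most $I_j(\ep_j)+o(1)$, then along a subsequence $g_j\to g$ in $\Gs$ and \eqref{conv} holds for all $t$, where $(g,u,\Ga)$ solves the local control problem.
\end{theorem}

\begin{proof}
The strains and dissipation measures are bounded uniformly in $t$, in $g\in Z_{\rm ad}$, and in $\ep\le1$. By dominated convergence, the costs converge whenever $g_j\to g$ and \eqref{conv} holds for all $t$. Since $Z_{\rm ad}$ is compact, Theorem~\ref{main} gives the following: every sequence of admissible non-local triples with vanishing tolerances has a subsequence that converges, together with its cost, to an admissible local triple. By Lemma~\ref{interp} such sequences exist, so $I_0$ is finite.

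Take a minimizing sequence for the local problem. By Theorem~\ref{converse}, the cost of its $l$-th term is within $1/l$ of the cost of a non-local triple with $h=0$ and $\de,\ep\le1/l$. A limit of these triples has cost $I_0$, and so solves the local problem.

Let $\bar\ep_j$ be the tolerances that Theorem~\ref{converse} provides for this solution. Then $\limsup_jI_j(\ep_j)\le I_0$. Now let $(g_j,u_j,K_j)$ be as in the statement. Every subsequence has a further subsequence that converges to an admissible local triple. Its cost is the limit of the non-local costs, so it is at most $I_0$, and it is at least $I_0$ by definition. Both remaining claims follow.
\end{proof}

\end{document}
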